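\documentclass[12pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}

\newcommand{\FF}{\mathbb F}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\OO}{\mathcal O}
\newcommand{\nH}{H^3_{\mathrm{nr}}}
\newcommand{\QZl}{\mathbb Q_l/\mathbb Z_l}
\newcommand{\dv}{\operatorname{div}}
\newcommand{\Cor}{\operatorname{Cor}}
\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Br}{\operatorname{Br}}
\newcommand{\Ker}{\operatorname{Ker}}
\newcommand{\Coker}{\operatorname{Coker}}

\title{On Galois descent for the third unramified cohomology group of a threefold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $X$ be a smooth projective threefold over a finite field of characteristic $p$. We prove that, away from $p$, the third unramified cohomology group of $X$ injects into the corresponding group over the algebraic closure. In particular, away from $p$, every Galois invariant class in the Chow group of one-cycles comes from a cycle defined over the ground field.
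\end{abstract}

\section{Introduction}

Let $\FF$ be a finite field of characteristic $p$, with absolute Galois group $G$, and let $l\neq p$ be a prime. Let $X/\FF$ be a smooth, projective, geometrically integral variety and put $\bar X=X\times_\FF\bar\FF$. Colliot-Th\'el\`ene and Kahn \cite[Th\'eor\`eme 6.8]{CTK} related the descent of cycles of codimension two to the group
$$\mathcal N(X)=\Ker[\nH(X,\QZl(2))\to\nH(\bar X,\QZl(2))].$$
Their result reads as follows.
\begin{quote}
\textit{There is an exact sequence of $l$-primary torsion groups}
\begin{multline}\label{ctk}
0\to\Ker[CH^2(X)\to CH^2(\bar X)]\{l\}\to H^1(G,H^3(\bar X,\ZZ_l(2))\{l\})\\
\to\mathcal N(X)\to\Coker[CH^2(X)\to CH^2(\bar X)^G]\{l\}\to0.
\end{multline}
\end{quote}

They also ask whether $\nH(X,\QZl(2))$ vanishes for every threefold \cite[Question 5.4]{CTK}. The arithmetic part of this question is whether $\mathcal N(X)=0$. The group $\mathcal N(X)$ is zero for surfaces \cite{CTSS}. It can be nonzero in dimension five, where Pirutka \cite{P} showed that cycles of codimension two need not descend. Scavia and Suzuki \cite{SS1} found geometrically trivial, non-algebraic cohomology classes in dimension four.

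In dimension three, the known results on descent and on vanishing concern special varieties: conic bundles \cite{PS}, separably rationally connected fibrations over a curve \cite{KT,T,TX}, products of a curve and a surface under conditions on the Galois action \cite{CTS,Sc}, and the cube of the Fermat cubic curve \cite{SS2}. In this note we settle the arithmetic part of the question for all threefolds.

\begin{theo}\label{main}
Let $\FF$ be a finite field of characteristic $p$ and let $X/\FF$ be a smooth, projective, geometrically integral variety of dimension $3$. For every prime $l\neq p$, the map
$$\nH(X,\QZl(2))\to\nH(\bar X,\QZl(2))$$
is injective.
\end{theo}

The theorem is unconditional and includes the prime $l=2$ when $p$ is odd. We prove nothing here about the geometric group $\nH(\bar X,\QZl(2))$, nor about the $p$-primary part.

\medskip
The proof is a series of reductions. We may assume that the class under study is killed by the extension $\FF'/\FF$ of degree $l$. It is then of the form $\chi\cup\beta$, where $\chi$ is a character of $G$ and $\beta\in K_2(\FF(X))$. Points of $X$ whose residue field contains $\FF'$ are invisible to $\chi$, and all the other points lie in one affine scheme $\Spec R$. In section \ref{sR} we show that $\beta$ can be taken in $K_2(R)$. In section \ref{sS} we deduce that the class is a sum of corestrictions of symbols $\chi\cup\{f,g\}$, where the divisors of $f$ and $g$ are norms from $\FF'$. In section \ref{sV} we prove that such symbols vanish, by using $(f,g)$ to fibre the threefold in curves over a surface.

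Several ingredients have classical models. The ring $R$ imitates the ring of regular functions of real algebraic geometry \cite{BCR}. Viewing an element of $K_2$ as a loop of matrices goes back to Karoubi and Villamayor. Taking norms from the closed points of an auxiliary variety is in the spirit of Kato and Saito \cite{KaS}, and our auxiliary variety is a space of twisted line bundles, as in the work of de Jong and Lieblich on the period-index problem (cf. \cite{Li}). The last step uses the local-global principle of Parimala and Suresh \cite{PS}.

\subsection{Reminders and notation}

For an abelian group $A$, we write $A\{l\}$ for its $l$-primary torsion subgroup. For $X$ smooth, projective and integral, $\nH(X,-)$ is the group of classes in the Galois cohomology of the function field whose residues at all points of codimension one are zero.

\paragraph{Inert and split fields.}
Let $\FF'/\FF$ be the extension of degree $l$, let $\sigma$ generate its Galois group, and let $\chi\in H^1(\FF,\ZZ/l)$ be a character defining it. A prime on an $\FF$-algebra or an $\FF$-scheme denotes base change to $\FF'$. All norm and push-forward maps for this base change are written $N$.

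A field $F\supset\FF$ is \emph{inert} if $F'$ is a field. Otherwise $F$ contains $\FF'$ and is called \emph{split}. A point or a valuation ring is inert or split according to its residue field.

For $\beta\in K_n^M(F)$ we have a class $\chi\cup\beta\in H^{n+1}(F,\mu_l^{\otimes n})$. It is zero if $F$ is split or if $\beta$ is a norm from $F'$. For $n\leq1$, it is zero only if $\beta$ is a norm. The operation $\chi\cup-$ commutes with corestriction, and with residues up to sign. We use the following consequence of the norm residue theorem (\cite[Proposition 5.2]{V1}, \cite{V2}).

\begin{itemize}
\item[(V)] \textit{If $\mu_l\subset\FF$, the kernel of $H^{n+1}(F,\mu_l^{\otimes n})\to H^{n+1}(F',\mu_l^{\otimes n})$ is $\chi\cup K_n^M(F)$.}
\end{itemize}

\paragraph{Local-global principles.}
The Kato complex $C(V)$ of an $\FF$-variety $V$ has terms
$$C_a(V)=\bigoplus_{x\in V,\ \dim\overline{\{x\}}=a}H^{a+1}(\FF(x),\mu_l^{\otimes a}),$$
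and its differentials are given by residues. The first statement below is due to Kerz and Saito \cite{KeS}; for surfaces see \cite{CTSS,Ka}. The second is the main theorem of Parimala and Suresh \cite{PS}.

\begin{itemize}
\item[(K)] \textit{If $V$ is smooth and projective, then $H_a(C(V))=0$ for $a\geq1$.}
\item[(PS)] \textit{Assume $\mu_l\subset\FF$. Let $E$ be the function field of a smooth projective surface over $\FF$, let $\theta\in H^2(E,\mu_l)$ be a symbol and let $\omega\in H^3(E,\mu_l^{\otimes2})$. If $\omega$ belongs to $\theta\cup E_v^*$ over the completion $E_v$ for every discrete valuation $v$ of $E$, then $\omega\in\theta\cup E^*$.}
\end{itemize}

\paragraph{Reminders on $K$-theory.}
Let $R$ be a localization of a smooth integral $\FF$-algebra. We have the spectral sequence of Quillen \cite[\S7.5]{Q}
$$E_1^{i,j}(R)=\bigoplus_{\mathrm{ht}\,x=i}K_{-i-j}(\FF(x))\ \Longrightarrow\ K_{-i-j}(R),$$
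with $d_r:E_r^{i,j}\to E_r^{i+r,j-r+1}$. The differential $d_1$ is the tame symbol $\partial$ on $K_2$ and the divisor map $\dv$ on $K_1$. Thus $E_2^{i,-i}(R)=CH^i(R)$. The norm $N$ is a morphism from the spectral sequence of $R'$ to that of $R$.

The Adams operation $\psi^2$ acts on the spectral sequence, and for $n\leq2$ it acts on $E_1^{i,-i-n}$ as multiplication by $2^{i+n}$ \cite[Th\'eor\`eme 4]{So}. Hence
\begin{equation}\label{adams}
d_2:E_2^{0,-2}(R)\to E_2^{2,-3}(R)\quad\text{is killed by }4.
\end{equation}

For a commutative ring $A$, the Steinberg group $St(A)$ is the universal central extension of the elementary group $E(A)$, and its kernel is $K_2(A)$ \cite{Mi}. The conjugation action of $GL(A)$ on $E(A)$ lifts functorially to $St(A)$ and is trivial on $K_2(A)$.

\subsection{Consequences of the theorem}

\begin{cor}\label{desc}
Let $X/\FF$ be as in Theorem \ref{main}.
\begin{itemize}
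\item[(i)] The cokernel of $CH^2(X)\to CH^2(\bar X)^G$ is a $p$-primary torsion group.
\item[(ii)] So is the cokernel of $CH^2(X)\to[CH^2(\bar X)/CH^2(\bar X)_{\mathrm{alg}}]^G$.
\item[(iii)] For $l\neq p$, the group $\Ker[CH^2(X)\to CH^2(\bar X)]\{l\}$ is isomorphic to $H^1(G,H^3(\bar X,\ZZ_l(2))\{l\})$.
\end{itemize}
\end{cor}

\begin{proof}
The cokernel in (i) is torsion by a transfer argument, so (i) and (iii) follow from (\ref{ctk}). The group $CH^2(\bar X)_{\mathrm{alg}}$ of algebraically trivial classes is a sum of equivariant images of groups $\mathrm{Pic}^0(\bar C)$, for smooth projective curves $C/\FF$, not necessarily geometrically connected. By Lang's theorem, $\mathrm{Frob}-1$ is surjective on it. Hence (i) implies (ii).
\end{proof}

Away from $p$, statement (ii) extends to all threefolds the surjectivity in the descent theorem of Koll\'ar and Tian \cite{KT}. The second part of the next statement removes the condition on the Galois action from the theorem of Colliot-Th\'el\`ene and Scavia \cite{CTS}.

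\begin{cor}\label{tate}
Let $X/\FF$ be as in Theorem \ref{main} and let $l\neq p$. Assume one of the following:
\begin{itemize}
\item[(i)] $\nH(\bar X,\QZl(2))=0$ and $X$ satisfies the Tate conjecture for divisors;
\item[(ii)] $X$ is the product of a curve and a geometrically $CH_0$-trivial surface, and every class in $H^4(\bar X,\ZZ_l(2))$ fixed by an open subgroup of $G$ comes from $CH^2(\bar X)\otimes\ZZ_l$.
\end{itemize}
Then $\nH(X,\QZl(2))=0$ and the cycle map $CH^2(X)\otimes\ZZ_l\to H^4(X,\ZZ_l(2))$ is surjective.
\end{cor}

\begin{proof}
Over $\FF$ and over $\bar\FF$, the torsion in the cokernel of the cycle map is the quotient of $\nH(-,\QZl(2))$ by its maximal divisible subgroup \cite[Th\'eor\`eme 2.2]{CTK}. Over $\FF$, the Tate conjecture for divisors and hard Lefschetz make the cokernel finite. So case (i) follows from Theorem \ref{main}.

In case (ii), $H^2(\bar X,\mathbb Q_l(1))$ is spanned by divisors. The group $\nH(\bar X,\QZl(2))$ has finite exponent by decomposition of the diagonal \cite{BS}, and it is divisible because the geometric cokernel is torsion-free. So we are in case (i).
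\end{proof}

From now on we assume that $\mu_l\subset\FF$. In sections \ref{sR} to \ref{sV}, $X/\FF$ is a smooth, projective, geometrically integral threefold and $K=\FF(X)$.

\section{Inert points and reduction to $K_2(R)$}\label{sR}

The norm form of $\FF'/\FF$ is anisotropic over every inert field. Substituting it into itself repeatedly, we obtain forms $\Phi$ over $\FF$ with the same property in any number of variables.

Embed $X$ in a projective space and evaluate such a form on the homogeneous coordinates. Its non-vanishing locus is an affine open subset $U\subset X$ containing all the inert points of $X$. Let $R$ be the localization of $\OO(U)$ at the set of functions which vanish at no inert point. Every inert point of $X$ lies in $\Spec R$. The rings $R$ and $R'$ are regular domains of dimension at most $3$, and the quotient of $R$ by an ideal of height at least $3$ is a finite ring.

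Every maximal ideal of $R$ is inert. Indeed, let $\mathfrak p=(r_1,\dots,r_m)$ be a prime of $\OO(U)$ lying in $\Spec R$. The function $\Phi(r_1,\dots,r_m)\in\mathfrak p$ must vanish at some inert point. Then all the $r_i$ vanish there, so that point contains $\mathfrak p$.

Fix a basis of $\FF'/\FF$, so that an element $x\in R'$ has $l$ \emph{coordinates} in $R$. The maximal ideals of $R'$ are the ideals $\mathfrak mR'$ with $\mathfrak m\subset R$ maximal, and
\begin{equation}\label{max}
x\in\mathfrak mR'\iff\text{all coordinates of $x$ lie in }\mathfrak m\iff Nx\in\mathfrak m.
\end{equation}
In particular, $x$ is a unit if and only if its row of coordinates is unimodular.

We call a unimodular row of length at least $2$ \emph{elementary} if elementary operations bring it to $(1,0,\dots,0)$. This holds if one entry is a unit, and it always holds over a finite ring. An elementary row over a quotient of $R$ lifts to a unimodular row over $R$. We also use the usual form of prime avoidance:

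\begin{itemize}
\item[(A)] \textit{Given $c_1,\dots,c_m\in R$ and an ideal $\mathfrak a$, there are $a_i\in\mathfrak a$ such that every prime which contains all the $c_i+a_i$, and does not contain $\mathfrak a$, has height at least $m$.}
\end{itemize}
To see this, choose $c_i+a_i$ outside those minimal primes over the preceding elements which do not contain $\mathfrak a$.

\begin{lem}\label{sk1}
We have $SK_1(R')=0$.
\end{lem}

\begin{proof}
It is enough to show that every unimodular row $(x_1,\dots,x_n)$ over $R'$ with $n\geq2$ is elementary.

Suppose $n\geq3$. Apply (A) to the $2l\geq4$ coordinates of $x_1,x_2$ and to $\mathfrak a=(Nx_3,\dots,Nx_n)$. This changes the row by elementary operations. By (\ref{max}), the new pair $(x_1,x_2)$ is unimodular. We can then make $x_3=1$, so the row is elementary.

Now consider a unimodular pair $(x,y)$. By (A) with $\mathfrak a=(Nx)$, we may assume that the ideal $\mathfrak b\subset R$ generated by the coordinates of $y$ has height at least $l$ or is the unit ideal. We claim that every unimodular row of length $l$ over $R/\mathfrak b$ is elementary.

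For $l\geq3$ this holds because $R/\mathfrak b$ is finite. For $l=2$, let $(a,b)$ be such a row. After adding a multiple of $a$ to $b$, we may assume that $b$ lies in no minimal prime over $\mathfrak b$. Put $\mathfrak c=\mathfrak b+(b)$. The ring $R/\mathfrak c$ is finite, so its unit $a$ is the norm of a unit $w$ of $R'/\mathfrak cR'$. The row of coordinates of $w$ is elementary, so $w$ lifts to a unit of $R'$. Thus $a$ is congruent modulo $\mathfrak c$ to a unit of $R$. One more elementary operation makes $a$ a unit of $R/\mathfrak b$, which proves the claim.

By (\ref{max}), every maximal ideal containing $Ny$ contains $\mathfrak b$. So the claim also holds over $R/(Ny)$. Again by (\ref{max}), the coordinates of $x$ form a unimodular row over $R/(Ny)$. Lifting this row, we find a unit of $R'$ which is congruent to $x$ modulo $Ny$, hence modulo $y$. Therefore $(x,y)$ is elementary.
\end{proof}

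\begin{lem}\label{ssprime}
\begin{itemize}
\item[(i)] We have $CH^2(R')=CH^3(R')=0$.
\item[(ii)] We have $E_2^{1,-2}(R')=0$.
\item[(iii)] The map $d_2:E_2^{0,-2}(R')\to E_2^{2,-3}(R')$ is surjective.
\end{itemize}
\end{lem}

\begin{proof}
A projective $R'$-module of rank at least $2$ has rank at least $4$ over $R$. By Serre's splitting theorem \cite[IV.2]{Ba}, it has an element which is nonzero modulo every maximal ideal of $R$. This element is unimodular over $R'$. So $K_0(R')=\ZZ\oplus\mathrm{Pic}(R')$, and $E_\infty^{2,-2}(R')=0$. Since $E_2^{0,-1}(R')=R'^*$ consists of permanent cycles, we get $CH^2(R')=0$.

Let $\mathfrak mR'$ be a maximal ideal of height $3$, and let $x,y\in\mathfrak mR'$ be part of a regular system of parameters at it. By (A) with $\mathfrak a=\mathfrak m^2$, we may assume that no other maximal ideal contains both $x$ and $y$. Then $R'/(x,y)$ is a discrete valuation ring, and the point $\mathfrak mR'$ is the divisor of a uniformizer. This proves (i).

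The groups $E_\infty^{1,-2}(R')$ and $E_\infty^{2,-3}(R')$ are subquotients of $SK_1(R')$, so they vanish by Lemma \ref{sk1}. The first is the kernel of $d_2:E_2^{1,-2}(R')\to CH^3(R')$, which gives (ii). The second is the cokernel of the map in (iii).
\end{proof}

\begin{lem}\label{ssR}
\begin{itemize}
\item[(i)] We have $E_2^{3,-4}(R)=0$.
\item[(ii)] Let $i\in\{1,2\}$. If $c\in E_1^{i,-i-1}(R)$ satisfies $\dv c=0$ and $\chi\cup c=0$, then $c=Nc'$ for some $c'\in E_1^{i,-i-1}(R')$ with $\dv c'=0$.
\item[(iii)] If $l=2$, the map $N:E_2^{2,-3}(R')\to E_2^{2,-3}(R)$ is surjective.
\end{itemize}
\end{lem}

\begin{proof}
(i) A closed point $x\in U$ lies on an integral curve in $U$ which is regular at $x$. The normalization $\Gamma$ of this curve is affine, so the tame symbol $K_2(\FF(\Gamma))\to\bigoplus_{y\in\Gamma}\FF(y)^*$ is surjective \cite{BMS}. Hence $\FF(x)^*$ consists of boundaries.

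(ii) The condition $\chi\cup c=0$ gives $c=Nc'$ for some $c'$. The cycle $\dv c'$ has zero push-forward. It is therefore supported above split points, with total multiplicity zero on each $\sigma$-orbit. So $\dv c'=(\sigma-1)z$ for a cycle $z$ of codimension $i+1$. By Lemma \ref{ssprime}(i), $z=\dv e$ for some $e$. Replace $c'$ by $c'-(\sigma-1)e$.

(iii) Let $B$ and $I$ be the kernel and the image of the restriction $C(X)\to C(X')$. A point of dimension $a$ has a residue field of $2$-cohomological dimension at most $a+1$. So the long exact sequence of a quadratic extension \cite{Ar} gives exact sequences of complexes
$$0\to B\to C(X)\to I\to0,\qquad0\to I\to C(X')\xrightarrow{\ N\ }C(X)\to0.$$
By (K), the second gives $H_2(I)=0$, and then the first gives $H_1(B)=0$.

Let $c\in E_1^{2,-3}(R)$ with $\dv c=0$. Since $\Spec R$ contains all inert points of $X$, the element $\chi\cup c\in B_1$ is a cycle. By (V), $B_2$ consists of the classes $\chi\cup b$ with $b\in E_1^{1,-3}(R)$. So after changing $c$ by a boundary $\partial b$ we have $\chi\cup c=0$, and (ii) applies.
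\end{proof}

\begin{prop}\label{red1}
Let $\beta\in K_2(K)$ be such that $\alpha=\chi\cup\beta$ is unramified on $X$. Then $\alpha=\chi\cup\beta_0$ for some $\beta_0$ in the image of $K_2(R)\to K_2(K)$.
\end{prop}

\begin{proof}
We may change $\beta$ by a norm from $K'$. Since $l\alpha=0$, we may also multiply $\alpha$ and $\beta$ by an integer prime to $l$.

By Lemma \ref{ssR}(ii), on $\Spec R$ we have $\partial\beta=Nc'$ with $\dv c'=0$. By Lemma \ref{ssprime}(ii), $c'=\partial\beta'$ for some $\beta'\in K_2(K')$. Replacing $\beta$ by $\beta-N\beta'$, we may assume $\beta\in E_2^{0,-2}(R)$.

Next we arrange that $d_2\beta=0$. If $l$ is odd, replace $\beta$ by $4\beta$ and use (\ref{adams}). If $l=2$, Lemmas \ref{ssR}(iii) and \ref{ssprime}(iii) give $\beta''\in E_2^{0,-2}(R')$ with $d_2\beta=Nd_2\beta''$, and we replace $\beta$ by $\beta-N\beta''$.

Finally $d_3\beta=0$ by Lemma \ref{ssR}(i). So $\beta$ is a permanent cycle and comes from $K_2(R)$.
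\end{proof}

\section{Loops of matrices and reduction to symbols}\label{sS}

\begin{prop}\label{red2}
Let $\beta\in K_2(R)$. There are finitely many finite extensions $K_i/K$ and elements $f_i,g_i\in K_i^*$, which are units in every inert valuation ring of $K_i$, such that
$$\chi\cup\beta=\sum_i\pm\Cor_{K_i/K}(\chi\cup\{f_i,g_i\})\quad\text{in }H^3(K,\mu_l^{\otimes2}).$$
\end{prop}

\begin{proof}
Let $q\in\FF[t]$ be monic and irreducible of degree $l$. Let $A$ be the ring of functions on the affine scheme $\PP^1_R\setminus\{q=0\}$. The function $\tau=t^l/q(t)\in A$ satisfies $\tau(0)=0$ and $\tau(\infty)=1$.

Write $\beta=\prod_a x_{i_aj_a}(r_a)$ in terms of the generators of $St(R)$, and choose $m\geq3$ larger than all the indices. Let $\gamma_0\in SL_m(\FF)$ be the companion matrix of $T^m+(-1)^m$, so that $\gamma_0e_i=e_{i+1}$ for $i<m$. Let $w_0\in St(\FF)$ be a lift of $\gamma_0$. Put
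$$w=\Big(\prod_a x_{i_aj_a}(\tau r_a)\Big)w_0\in St(A),$$
and let $\gamma\in SL_m(A)$ be its image. Then
$$w(0)=w_0,\qquad w(\infty)=\beta w_0,\qquad\gamma(0)=\gamma(\infty)=\gamma_0.$$

Let $T^m+\sum_{0<i<m}c_iT^i+(-1)^m$ be the characteristic polynomial of $\gamma$ and let $\kappa$ be its companion matrix. The element
$$w_1=w_0\prod_{0<i<m}x_{im}(-c_i)\in St(A)$$
lifts $\kappa$. The $c_i$ vanish at $0$ and $\infty$, so $w_1(0)=w_1(\infty)=w_0$.

Let $h$ be the matrix with columns $e_1,\gamma e_1,\dots,\gamma^{m-1}e_1$ and put $\delta=\det h$. We have $\gamma h=h\kappa$ and $h(0)=h(\infty)=1$. Therefore
$$\xi=(h^{-1}wh)\,w_1^{-1}$$
is an element of $K_2(A[1/\delta])$. Written additively, it satisfies $\xi(0)=0$ and $\xi(\infty)=\beta$.

Apply the reciprocity law \cite[\S7.4]{GS} to $\{t,\xi\}\in K_3^M(K(t))$. We obtain
$$\beta=\pm\sum_{P\neq0,\infty}N_{K(P)/K}\{t(P),\partial_P\xi\}\quad\text{in }K_2(K),$$
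where $P$ runs over the closed points of $\PP^1_K$. Only the zeros of $q$ and of $\delta$ contribute. The zero of $q$ is split, so its contribution is killed by $\chi$.

Let $P$ be a zero of $\delta$ and let $V$ be an inert valuation ring of $K(P)$. Its centres on $X$ and on $\PP^1_\FF$ are inert. So $R\subset V$, and evaluation at $P$ is a homomorphism $A\to V$, which sends $\delta$ to $0$. Since $\delta(0)=\delta(\infty)=1$, the centre of $V$ on $\PP^1_\FF$ is neither $0$ nor $\infty$. Thus $t(P)\in V^*$.

We also have $\gamma(P)\in SL_m(V)$, so the eigenvalues of $\gamma(P)$ and their inverses are integral over $V$. By Lemma \ref{tame} of the appendix, $\partial_P\xi$ is a product of integral powers of these eigenvalues. Thus $\partial_P\xi\in V^*$.
\end{proof}

\section{Symbols whose divisors are norms}\label{sV}

\subsection{Notation and statement}

\begin{prop}\label{van}
Let $f,g\in K^*$. Assume that $\dv f$ and $\dv g$ are norms of divisors on $X'$. Then $\chi\cup\{f,g\}=0$ in $H^3(K,\mu_l^{\otimes2})$.
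\end{prop}

By restriction and corestriction, we may replace $\FF$ by a finite extension of degree prime to $l$. We do so without comment whenever we need a general member of a linear system.

Write $\dv f=N\Delta_1$ and $\dv g=N\Delta_2$. Choose a very ample divisor $H$ on $X$ such that $H+\Delta_1$ and $H+\Delta_2$ are very ample on $X'$. Choose divisors on $X'$
$$D_1\in|H+\Delta_1|,\qquad D_2\in|H+\Delta_2|,\qquad D_3,D_4\in|H|,$$
such that the $4l$ divisors $\sigma^aD_j$ are smooth and their sum has simple normal crossings. By Bertini's theorem this is a nonempty open condition on the Weil restriction of the product of the four linear systems. Multiplying $f$ and $g$ by norms from $K'$ does not change $\chi\cup\{f,g\}$, so we may assume
$$\dv f=ND_1-ND_3,\qquad\dv g=ND_2-ND_4.$$
In particular, each $ND_j$ is linearly equivalent to $lH$, and $f,g$ are algebraically independent.

Let $S=\PP^1\times\PP^1$, with function field $E=\FF(f,g)\subset K$. Consider the four lines
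$$L_1=\{f=0\},\quad L_2=\{g=0\},\quad L_3=\{f=\infty\},\quad L_4=\{g=\infty\}$$
and the four points $s_j=L_j\cap L_{j+1}$, with indices modulo $4$. Let $\mathcal C\subset X\times S$ be the family of intersections of a member of the pencil $\langle ND_1,ND_3\rangle$ with a member of the pencil $\langle ND_2,ND_4\rangle$. The generic point of $X$ defines a point of $\mathcal C_E$ with residue field $K$.

The fibres of $\mathcal C$ over the lines $L_j$ are complete intersection curves. So $\mathcal C$ is flat of relative dimension one over an open subset $S^\circ\subset S$ containing these lines. We need two descriptions of these fibres.

\begin{itemize}
\item[(a)] The fibre $\mathcal C_{s_j}$ has $l^2$ geometric components $\sigma^aD_j\cap\sigma^bD_{j+1}$. They are defined over $\FF'$ and permuted freely by $\sigma$.
\item[(b)] Over $L'_j$, the family $\mathcal C'$ is the union of $l$ flat families $\mathcal C_{j,a}$, cut out on the surfaces $\sigma^aD_j$ by the pencil $\langle ND_{j-1},ND_{j+1}\rangle$. Each has a geometrically irreducible generic fibre. Indeed, $\mathcal C_{j,a}$ is the blow-up of a smooth surface at a nonempty reduced base scheme. Over $\bar\FF$, its generic fibre is thus a regular integral curve with a rational point.
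\end{itemize}

Finally, put
$$\theta=\chi\cup(fg)\in\Br(E),\qquad\omega=\chi\cup\{f,g\}\in H^3(E,\mu_l^{\otimes2}).$$
Since $\chi\cup(-1)\in\Br(\FF)=0$, we have
\begin{equation}\label{div}
\omega=\theta\cup(g).
\end{equation}

\subsection{A splitting surface for $\theta$}

\begin{lem}\label{surf}
There are a smooth projective integral surface $Y$, a morphism $Y\to S$, points $y_j\in Y(\FF)$ above $s_j$, and integral curves $Z_j\subset Y$ above $L_j$, such that:
\begin{itemize}
\item[(i)] $Y\to S$ is \'etale at the four points $y_j$;
\item[(ii)] $Z_j$ passes through $y_{j-1}$ and $y_j$;
\item[(iii)] $\theta$ is zero in $\Br(K\otimes_E\FF(Y))$.
\end{itemize}
\end{lem}

\begin{proof}
Write $\dv(fg)=N\Delta$. Consider the cyclic algebra $\bigoplus_{i<l}K'e^i$, where $ex=\sigma(x)e$ and $e^l=fg$. Its class generates the same subgroup of $\Br(K)$ as $\theta$. It contains the Azumaya algebra on $X$
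$$\mathcal A=\bigoplus_{i=0}^{l-1}\OO_{X'}(\Delta+\sigma\Delta+\dots+\sigma^{i-1}\Delta)\,e^i.$$
This algebra has degree $l$, and its pull-back to $X'$ is $\mathcal End(\mathcal V)$ for a vector bundle $\mathcal V$ of rank $l$.

\medskip
\emph{The parameter space.}
Let $M\to S^\circ$ be the locally closed subscheme of the relative Quot scheme which parametrizes quotients of left $\mathcal A$-modules $\mathcal A|_{\mathcal C_s}\to\mathcal M$, where $\mathcal M$ is locally free of rank $l$ on $\mathcal C_s$ and $H^1(\mathcal C_s,\mathcal M)=0$.

After base change to $\bar\FF$, such a quotient is given by a line bundle $\mathcal L$ and a nowhere vanishing section of $\mathcal M=\mathcal V\otimes\mathcal L$. Line bundles on curves lift to infinitesimal thickenings of the base, and the section lifts because $H^1=0$. So $M\to S^\circ$ is smooth. Line bundles with given degrees on the components of a curve form an irreducible family \cite[\S9.2]{BLR}. So, in a geometric fibre of $M\to S^\circ$, the locus where $\mathcal M$ has given degrees on the components of $\mathcal C_s$ is irreducible or empty.

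\medskip
\emph{The points $y_j$.}
The Brauer group of a proper curve over a finite field is zero, even if the curve is singular \cite[\S5.6]{CTSk}. Hence $\mathcal A|_{\mathcal C_{s_j}}=\mathcal End(\mathcal M_j)$ for a bundle $\mathcal M_j$ of rank $l$ defined over $\FF$. Put $r_j=(\deg\mathcal M_j)/l$. By Galois invariance, $r_j$ is the degree of $\mathcal M_j$ on each of the curves
$$\sigma^aD_j\cap ND_{j+1}\qquad\text{and}\qquad ND_j\cap\sigma^bD_{j+1}.$$
Geometrically $\mathcal M_j$ is a twist of $\mathcal V$ by a line bundle, so
$$r_j\equiv c_1(\mathcal V)\cdot D_j\cdot lH\equiv0\pmod l.$$

By (a) and the Weil estimates, a component of $\mathcal C'_{s_j}$ carries a divisor of degree one supported at smooth points of $\mathcal C'_{s_j}$. Twisting $\mathcal M_j$ by the norm of this divisor adds $l$ to $r_j$. We can therefore make the four integers $r_j$ equal.

Now twist all the $\mathcal M_j$ by the same large multiple of $H$. The $r_j$ still have a common value $r$, and the $\mathcal M_j$ are globally generated with $H^1=0$. Since $l\geq2$, a general section of $\mathcal M_j$ vanishes nowhere. It defines a point $y_j\in M(\FF)$ above $s_j$.

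\medskip
\emph{The curves $Z_j$.}
Let $M_j\subset M\times_SL_j$ be the locus where $\mathcal M$ has degree $r$ on the fibre of each $\mathcal C_{j,a}$. It is open and closed, defined over $\FF$, and it contains $y_{j-1}$ and $y_j$. It is smooth over $L_j$, and by (b) its generic fibre is geometrically irreducible. So $M_j$ is a smooth, geometrically irreducible, quasi-projective variety. By Bertini's theorem, applied to hypersurfaces of large degree with prescribed tangent vectors at the two points, it contains an integral curve $Z_j$ through $y_{j-1}$ and $y_j$ which is \'etale over $L_j$ at both points.

\medskip
\emph{The surface $Y$.}
At $y_j$, the connected curve $Z=\bigcup_iZ_i$ has two smooth branches with distinct tangents. Its tangent space there is a plane which maps isomorphically onto $T_{s_j}S$. Take an affine open subset containing the four points in the component of $M$ through $Z$, and let $n+2$ be its dimension. By the Chinese remainder theorem there are $n$ functions vanishing on $Z$ whose differentials cut out these four planes. Their zero scheme is \'etale over $S$ at each $y_j$.

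The unique component of this zero scheme through $y_j$ contains the generic point of $Z_{j+1}$, hence contains $y_{j+1}$. So a single component passes through all four points. Let $Y$ be a smooth projective model of it which maps to $S$ and is unchanged near the $y_j$. Replace the $Z_j$ by their closures in $Y$. Then (i) and (ii) hold.

The generic point of $Y$ gives an $\mathcal A$-module of rank $l$ on $\mathcal C_{\FF(Y)}$. So $\mathcal A$ splits on this curve, and (iii) follows.
\end{proof}

\subsection{Proof of Proposition \ref{van}}

Let $Y$ be as in Lemma \ref{surf} and put $E_1=\FF(Y)$. This is a finite separable extension of $E$. We first lift $\omega$ to $E_1$.

The class $\omega$ is ramified on $S$ only along the lines $L_j$. Its residue $\rho_j\in\Br(\FF(L_j))$ has opposite local invariants at $s_{j-1}$ and $s_j$, and zero invariants elsewhere. By class field theory, there is a class $\tilde\rho_j\in\Br(\FF(Z_j))$ killed by $l$ which has these same invariants at $y_{j-1}$ and $y_j$, and zero invariants at all other places.

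The family $(\tilde\rho_j)$ is a cycle in $C_1(Y)$, because $(\rho_j)$ is a cycle in $C_1(S)$. By (K), it is the family of residues of a class $\tilde\omega\in H^3(E_1,\mu_l^{\otimes2})$. Corestriction adds the local invariants above a given place, so $\Cor_{E_1/E}\tilde\omega$ and $\omega$ have the same residues on $S$. By (K) for $S$,
\begin{equation}\label{cor}
\omega=\Cor_{E_1/E}\tilde\omega.
\end{equation}

We now check the hypothesis of (PS) for $\tilde\omega$ and the symbol $\theta$. Let $v$ be a discrete valuation of $E_1$.

Suppose that the centre of $v$ on $Y$ is a curve. The residue field has cohomological dimension $2$, so a class in $H^3(E_{1,v},\mu_l^{\otimes2})$ is determined by its residue. If the curve is not one of the $Z_j$, then $\tilde\omega$ is zero over $E_{1,v}$. If it is $Z_j$, then $v(fg)=\pm1$ by Lemma \ref{surf}(i), so $\theta$ has residue $\pm\chi$. The nonzero invariants of $\tilde\rho_j$ lie at rational points, so $\FF'$ splits $\tilde\rho_j$. Hence $\tilde\rho_j=\chi\cup(\bar u)$ for some unit $u$ at $v$, and $\tilde\omega=\pm\theta\cup(u)$ over $E_{1,v}$.

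Suppose that the centre of $v$ is a closed point $y$. Then $E_{1,v}$ contains the henselization $\OO^h_{Y,y}$. A class of degree $3$ over the fraction field of this ring is zero if all its residues are zero. Indeed, by \cite{BO} it comes from $H^3(\OO^h_{Y,y},\mu_l^{\otimes2})=H^3(\FF(y),\mu_l^{\otimes2})=0$. The residues in question are determined by the local invariants on the branches through $y$. Therefore $\tilde\omega$ is zero over $E_{1,v}$ if $y$ is not one of the $y_j$. If $y=y_j$, then $\tilde\omega=\omega$ over $E_{1,v}$, and we apply (\ref{div}).

By (PS) we have $\tilde\omega=\theta\cup(c)$ for some $c\in E_1^*$. By Lemma \ref{surf}(iii), $\tilde\omega$ vanishes over $K\otimes_EE_1$. By (\ref{cor}), the image of $\omega$ in $H^3(K,\mu_l^{\otimes2})$ is the corestriction of that zero class. \qed

\section{End of the proof of Theorem \ref{main}}

Let $\FF$ again be an arbitrary finite field. Suppose that $\mathcal N(X)\neq0$, and choose $\alpha\in\mathcal N(X)$ of order $l$. For any field $F\supset\FF$, the theorem of Merkurjev and Suslin \cite{MS} identifies $H^3(F,\mu_l^{\otimes2})$ with the $l$-torsion of $H^3(F,\QZl(2))$. So we may view $\alpha$ as an unramified class in $H^3(K,\mu_l^{\otimes2})$.

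The class $\alpha$ is killed by some finite extension of $\FF$, but by none of degree prime to $l$. After a finite extension of $\FF$, we may therefore assume that $\mu_l\subset\FF$, that $\alpha\neq0$, and that $\alpha$ vanishes over $K'$.

By (V), $\alpha=\chi\cup\beta$ with $\beta\in K_2(K)$. By Propositions \ref{red1} and \ref{red2}, it is enough to prove that
$$\chi\cup\{f,g\}=0\quad\text{in }H^3(K_1,\mu_l^{\otimes2})$$
whenever $K_1/K$ is finite and $f,g\in K_1^*$ are units in all inert valuation rings of $K_1$.

This is clear if $K_1$ is split, so assume that $K_1$ is inert. We may replace $K_1$ by an extension of degree prime to $l$; the condition on $f$ and $g$ is preserved. By Gabber's theorem on alterations of degree prime to $l$ \cite[Theorem 2.1]{IT}, we may then assume that $K_1$ is the function field of a smooth projective threefold $X_1$. Since $K_1$ is inert, the field of constants of $X_1$ has degree prime to $l$ over $\FF$. We take it as the new ground field.

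Every prime divisor of $X_1$ occurring in $\dv f$ or $\dv g$ is split, so it is the norm of a prime divisor of $X_1'$. Proposition \ref{van} gives $\chi\cup\{f,g\}=0$. Hence $\alpha=0$, a contradiction. \qed

\subsection*{Appendix: computation of a tame symbol}

The following lemma is a variant of the classical formula for the tame symbol of two commuting matrices. We include a proof.

Let $\OO$ be a discrete valuation ring with uniformizer $\pi$, fraction field $F$ and residue field $k$. Let $\gamma\in SL_m(\OO)$ and $h\in GL_m(F)$ be such that $h^{-1}\gamma h\in SL_m(\OO)$. Choose lifts $w,w_1\in St(\OO)$ of $\gamma$ and $h^{-1}\gamma h$, and put
$$r(\gamma,h)=\partial\big((h^{-1}wh)\,w_1^{-1}\big)\in k^*.$$
This does not depend on the lifts, since $\partial$ is trivial on $K_2(\OO)$.

\begin{lem}\label{tame}
If $h$ has entries in $\OO$, then $r(\gamma,h)$ is a product of integral powers of eigenvalues of the reduction of $\gamma$ modulo $\pi$.
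\end{lem}

\begin{proof}
The group $K_2(F)$ is central in $St(F)$ and fixed under conjugation. So $r(\gamma,h)$ is multiplicative in $\gamma$, and
$$r(\gamma,h_1h_2)=r(\gamma,h_1)\,r(h_1^{-1}\gamma h_1,h_2)$$
whenever the terms are defined. Moreover $r(\gamma,h)=1$ for $h\in GL_m(\OO)$.

The lattices $\Lambda_i=h\OO^m+\pi^i\OO^m$ are stable under $\gamma$. They decrease from $\OO^m$ to $h\OO^m$ and satisfy $\pi\Lambda_i\subset\Lambda_{i+1}$. Choosing adapted bases at each step does not change the characteristic polynomial of $\gamma$. We are thus reduced to the case $h=\mathrm{diag}(\pi,\dots,\pi,1,\dots,1)$, with $\pi$ repeated $n$ times.

In this case $\gamma$ lies in the group $P\subset SL_m(\OO)$ of block matrices $\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ with $a$ of size $n$ and $b\equiv0$ modulo $\pi$. We claim that $r(\gamma,h)=(\det\bar a)^{\varepsilon}$, where the sign $\varepsilon$ depends only on conventions. This proves the lemma, since $\det\bar a$ is a product of eigenvalues of $\bar\gamma$.

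Both sides are homomorphisms on $P$. By Gaussian elimination, $P$ is generated by the elementary and the diagonal matrices which it contains. On elementary matrices both sides equal $1$, because conjugation by $h$ sends $x_{ij}(y)$ to $x_{ij}(h_{ii}^{-1}yh_{jj})$. For $\gamma=\mathrm{diag}(d_1,\dots,d_m)$ we may take $w_1=w$. The resulting commutator is $\prod_{i\leq n}\{\pi,d_i\}^{\pm1}$ by \cite[Lemma 8.3]{Mi}, and its tame symbol is $(\bar d_1\cdots\bar d_n)^{\varepsilon}$.
\end{proof}

\end{document}
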